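# Regularity of weakly $n$-harmonic maps and $H$-systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every weakly $n$-harmonic map of class $W^{1,n}$ from a domain in $\mathbb R^n$ into a closed manifold is locally $C^{1,\beta}$. The same holds for every weak solution of the $n$-dimensional $H$-system with bounded $H$. The proof gauges the nonlinear flux, as Da Lio and Rivière do in two dimensions, and applies a neck estimate for it around every point of the domain.

## 1. Introduction

Let $U\subset\mathbb R^n$ be open and write $\Delta_nu=\operatorname{div}(|\nabla u|^{n-2}\nabla u)$. Let $N\subset\mathbb R^m$ be a closed submanifold with second fundamental form $\mathrm{II}$. A map $u\in W^{1,n}(U,N)$ is *weakly $n$-harmonic* if, in the sense of distributions,
$$\Delta_nu=|\nabla u|^{n-2}\,\mathrm{II}_u(\nabla u,\nabla u).\tag{1.1}$$
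The *$H$-system* for $u\in W^{1,n}(U,\mathbb R^{n+1})$ is
$$-\Delta_nu=H(u)\,\partial_1u\times\dots\times\partial_nu .\tag{1.2}$$
For $n=2$, weak solutions are continuous. This is due to Hélein [He] for (1.1), and to Rivière [R] for (1.2) with bounded $H$, which was Heinz's conjecture. For $n\ge3$, continuity has been a well-known open problem for both systems [SS].

### Previous results for $n\ge3$

For (1.1), regularity is known for minimizers [HL], and for spheres and homogeneous targets [St, MY, TW]. For general targets it is known if $u\in W^{n/2,2}$ [MPS]. More generally, Martino and Schikorra [MS1] proved it when $\nabla u$ lies in the Lorentz space $L^{(n,2)}\subsetneq L^n$.

For (1.2), continuity is known in the following cases:

- $H$ is constant [MY];
- $H$ is bounded and Lipschitz, and $\nabla u\in L^{(n,n/(n-1))}$ [MS1];
- $H$ is bounded and continuous, and $u$ is locally bounded (Fusco, Kristensen, Leone and Verde) or has bounded distortion (Kolasiński [K]).

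The paper [K], from October 2026, surveys further special cases. It records that the problem is open even for bounded Lipschitz $H$.

Rivière's two-dimensional proof uses only an antisymmetric potential. For $n\ge3$ this structure is not enough: there are discontinuous solutions of $n$-Laplace systems with antisymmetric $L^n$ potentials [MS2, Sc].

### New results

Throughout, $n\ge3$. For $\xi\in\mathbb R^{m\times n}$, let $J(\xi)$ be the Euclidean norm of the vector of all $2\times2$ minors of $\xi$.

**Theorem A.** *Let $N$ be a compact $C^2$ submanifold of $\mathbb R^m$ without boundary, or let $N=\mathbb R^m$. Let $P(y)$ be the orthogonal projection onto $T_yN$. Suppose that $u\in W^{1,n}(U,N)$, that $\Delta_nu\in L^1(U)$, and that*
$$|P(u)\Delta_nu|\le\Lambda\,|\nabla u|^{n-2}J(\nabla u)\quad\text{a.e.}\tag{1.3}$$
*Then $u\in C^{1,\beta}_{\rm loc}(U)$ for some $\beta>0$. Moreover, there are $\varepsilon_0,\alpha,C>0$, depending only on $n,N,\Lambda$, such that*
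$$[u]_{C^\alpha(B_{R/2}(x))}\le CR^{-\alpha}\|\nabla u\|_{L^n(B_R(x))}$$
*whenever $B_R(x)\subset U$ and $\|\nabla u\|_{L^n(B_R(x))}\le\varepsilon_0$.*

**Corollary.** *Every weakly $n$-harmonic map into a closed $C^2$ submanifold is locally $C^{1,\beta}$. So is every weak solution of (1.2) with $H$ bounded and Borel.*

Indeed, (1.1) gives $P(u)\Delta_nu=0$. In (1.2), the length of the vector product is the product of the singular values of $\nabla u$, which is at most $|\nabla u|^{n-2}J(\nabla u)$.

This settles both problems as posed in [SS], that is, in the interior of Euclidean domains. We do not treat boundary regularity or general domain metrics.

The main tool is an inequality of Wente type. Fix
$$q=n-\tfrac12,\qquad s=\frac q{n-1}\in\Big(1,\frac n{n-1}\Big),\qquad\gamma=\frac1{n-1},\qquad Z(\xi)=|\xi|^{n-2}\xi .$$
Write $\langle f\rangle_{p,V}=(|V|^{-1}\int_V|f|^p)^{1/p}$, and let $M$ be the Hardy–Littlewood maximal operator. We identify $\mathbb R^{m\times n}$-valued fields with $\mathbb R^m$-valued 1-forms.

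Call $\theta\in L^n(U,\mathbb R^{m\times n})$ *admissible* if $\operatorname{div}Z(\theta)\in L^1$ and $d\theta\in L^{n/2}$. Its *defect* is the finite measure
$$\nu=\nu_\theta=\big(|\operatorname{div}Z(\theta)|+|\theta|^{n-2}|d\theta|+|d\theta|^{n/2}\big)\,dx .$$
Put
$$a(z,r)=r\langle\theta\rangle_{q,B_r(z)},\qquad D(z,r)=\nu(B_r(z))+a(z,r)^{n-1}.$$

**Theorem B.** *Let $\theta$ be admissible on $B_4$ with $\|\theta\|_{L^n(B_4)}\le1$, and let $W=(M(1_{B_4}|\theta|^q))^{1/q}$. Then*
$$\int_{B_1}W^{n-2}J(\theta)\le C(n,m)\,D(0,4)^{n/(n-1)} .$$

### The idea and its sources

Da Lio and Rivière [DR] study $p$-harmonic systems on the two-dimensional disc. They gauge the nonlinear flux so that it obeys a conservation law. On a degenerating annulus they then split off the conserved radial mode $C_*\nabla\log r$, and bound what remains in a norm that is summable over scales ([DR, §4.2], building on [LR]). They use this to control necks as $p\to2$.

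We also gauge the flux, and our neck estimate resembles theirs. Their exact conservation law rests on a two-dimensional Wente lemma, so we instead keep the failure of conservation as the measure $\nu$. The proof has three stages.

1. The distance of the gauged flux from its radial mode is summable over scales, with a bound *linear* in $\nu$ (Proposition 5).
2. Radial modes have rank one, so $J$ vanishes on them. Integrating the neck estimate over all centres against $\nu$ gives Theorem B.
3. For maps into $N$, the curvature of the antisymmetric potential is bounded by $J(\nabla u)$. In a Coulomb gauge, $\nu$ is therefore controlled by the left side of Theorem B. Since $n/(n-1)>1$, the estimates close.

The curvature bound is the structure we use beyond antisymmetry. Coulomb gauges were applied to (1.1) in [W, MS1]. Section 3 follows the truncation methods for measure data in [DHM, KM]. Our covering arguments use the approximation idea of [CP].

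## 2. Preliminaries

Unless stated otherwise, constants in $\lesssim$ and $\approx$ depend only on $n$ and $m$. We use the standard inequalities
$$|Z(\xi)-Z(\zeta)|\approx(|\xi|+|\zeta|)^{n-2}|\xi-\zeta|,\qquad (Z(\xi)-Z(\zeta))\cdot(\xi-\zeta)\approx(|\xi|+|\zeta|)^{n-2}|\xi-\zeta|^2.\tag{2.1}$$
Also $J(Q\xi)=J(\xi)\le|\xi|^2$ for $Q\in O(m)$, and
$$J(\xi)\lesssim(|\xi|+|\zeta|)\,|\xi-\zeta|\quad\text{if }\operatorname{rank}\zeta\le1.\tag{2.2}$$

The dilation $\theta\mapsto r\theta(z+r\,\cdot)$ preserves the $L^n$ norm, $\nu$ and $a$ on corresponding sets. Since $n/2\le n-1$,
$$\nu_{\theta/A}\lesssim A^{1-n}\nu_\theta\quad\text{for }0<A\lesssim1.\tag{2.3}$$

Suppose $Y\in L^{n/(n-1)}$ and $\operatorname{div}Y\in L^1$. By mollification, $\operatorname{div}Y$ may be tested with maps in $W^{1,n}_0\cap L^\infty$, and the product rule holds with factors in $W^{1,n}\cap L^\infty$.

We quote four results.

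**(F1)** [U1] There is $\alpha_0\in(0,1)$ such that, if $h\in W^{1,n}_{\rm loc}(U,\mathbb R^m)$, $\Delta_nh=0$ and $U'\Subset U$, then
$$\|\nabla h\|_{C^{\alpha_0}(U')}\le C(U,U')\|\nabla h\|_{L^q(U)}.$$
The usual statement has $L^n$ on the right. The Caccioppoli and Sobolev–Poincaré inequalities lower this to $L^q$.

**(F2)** [IL] On a ball, if $\theta\in L^n$ and $d\theta\in L^{n/2}$, then $\theta=\nabla v+g$ with $v\in W^{1,n}$ and $\|g\|_n\lesssim\|d\theta\|_{n/2}$.

**(F3)** [U2, Theorem 1.3] Let $\Omega$ be a smooth $\mathfrak{so}(m)$-valued 1-form on a fixed closed ball. Suppose its curvature $F_\Omega=d\Omega+\Omega\wedge\Omega$ is sufficiently small in $L^{n/2}$. Then there is an $SO(m)$-valued $Q\in W^{2,n/2}$ such that $\omega=Q\Omega Q^T-dQ\,Q^T$ satisfies $\operatorname{div}\omega=0$ and $\|\omega\|_{W^{1,n/2}}\lesssim\|F_\Omega\|_{n/2}$.

**(F4)** Let $0<\sigma<1$ and $f\in L^1(\mathbb R^n)$. Then $M((Mf)^\sigma)\le C_\sigma(Mf)^\sigma$ [CR], and $\int_V(Mf)^\sigma\le C_\sigma|V|^{1-\sigma}\|f\|_1^\sigma$ (Kolmogorov). For $g\ge0$, the potential $I_1g=|x|^{1-n}*g$ satisfies $I_1g\lesssim\|g\|_{n/(n-1)}^{\gamma}(Mg)^{1-\gamma}$ [Hd].

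## 3. Fields with small defect

The next lemma assumes no uniform bound in $L^n$.

**Lemma 1.** *Let $\theta_j$ be admissible on $U$ and bounded in $L^q_{\rm loc}$, with $\nu_{\theta_j}\to0$ on compact sets. Then a subsequence converges in $L^q_{\rm loc}$. The limit is locally of the form $\nabla h$, with $h\in W^{1,n}$ and $\Delta_nh=0$.*

*Proof.* It suffices to work on a ball $B\Subset U$. By (F2), $\theta_j=\nabla v_j+g_j$ with $\|g_j\|_n\to0$ and $\int_Bv_j=0$. Along a subsequence, $v_j\to v$ weakly in $W^{1,q}$ and a.e.

Let $\Phi(y)=n\big(1-(1+|y|)^{-1/n}\big)y/|y|$. This map is $C^1$, with $|\Phi(y)|\le\min(n,|y|)$ and $D\Phi(0)=I$. Its derivative is symmetric, and
$$(1+|y|)^{-1-1/n}I\le D\Phi(y)\le C(1+|y|)^{-1}I .$$
Take $t>0$, a Lipschitz map $\varphi$, and $\chi\in C_c^\infty(B,[0,1])$. Put $S_j=D\Phi((v_j-\varphi)/t)$. Testing with $\chi\,t\,\Phi((v_j-\varphi)/t)$ gives
$$\int\chi\,Z(\theta_j)\cdot S_j(\theta_j-g_j-\nabla\varphi)\le nt\,\nu_{\theta_j}(B)+\int|\nabla\chi|\,|\theta_j|^{n-1}\min(nt,|v_j-\varphi|).\tag{3.1}$$
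For symmetric $S\ge0$ we have
$$Z(\xi)\cdot S(\xi-b)\ge\tfrac12|\xi|^{n-2}(\xi\cdot S\xi-b\cdot Sb).\tag{3.2}$$
Set $X_j=\int\chi|\theta_j|^n(1+|v_j|)^{-1-1/n}$. Since $n/(n-2)\ge1+1/n$, Hölder's inequality gives
$$\int\chi|\theta_j|^{n-2}|S_j||g_j|^2\le C_{t,\varphi}\,X_j^{(n-2)/n}\|g_j\|_n^2 .\tag{3.3}$$

*Step 1: bounds.* Take $t=1$ and $\varphi=0$. Then (3.1)–(3.3) give $X_j\le C_\chi+o(1)X_j^{(n-2)/n}$. So $X_j$ is bounded for each $\chi$, and (3.3) tends to zero for all fixed $t,\varphi,\chi$.

It follows that $(1+|v_j|)^{1-1/n-1/n^2}$ is bounded in $W^{1,n}_{\rm loc}$. Hence $v_j$ is bounded in $L^p_{\rm loc}$ for every $p<\infty$. By Hölder's inequality and the bound on $X_j$, the sequence $\theta_j$ is bounded in $L^p_{\rm loc}$ for every $p<n$.

*Step 2: strong convergence.* Use Lipschitz approximation of Sobolev maps and Egorov's theorem. They give compact sets $K\subset B$, with $|B\setminus K|$ arbitrarily small, and Lipschitz maps $\varphi$ such that $v_j\to v=\varphi$ uniformly on $K$. In particular $\nabla v=\nabla\varphi$ a.e. on $K$.

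By Step 1, $\theta_j$ is bounded in $L^n(K)$, so $\theta_j\rightharpoonup\nabla\varphi$ in $L^n(K)$. Also $S_j\to I$ uniformly on $K$. Choose $\chi=1$ on $K$ in (3.1), and use (3.2) and (3.3) outside $K$. We obtain
$$\limsup_j\int_KZ(\theta_j)\cdot(\theta_j-\nabla\varphi)\le C_\chi t+C_\varphi\,|\operatorname{supp}\chi\setminus K|^{1-(n-2)/q}.$$
Let $t\to0$, and then shrink $\operatorname{supp}\chi$ to $K$. This shows that the left side is at most $0$. By weak convergence and (2.1), $\theta_j\to\nabla v$ in $L^n(K)$.

Thus $\theta_j\to\nabla v$ in measure. By Step 1 the convergence holds in $L^q_{\rm loc}$. Hence $\operatorname{div}Z(\nabla v)=0$.

*Step 3: finite energy.* Take $\varphi=0$. By Step 1, the last term in (3.1) is bounded independently of $j$ and $t$. By (3.2), (3.3) and Fatou's lemma,
$$\int\chi|\nabla v|^n(1+|v|/t)^{-1-1/n}\le C_\chi .$$
Letting $t\to\infty$ gives $v\in W^{1,n}_{\rm loc}(B)$. ∎

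Arguing by contradiction and using (F1), we obtain the following.

**Lemma 2.** *Let $U'\Subset U$ be concentric balls or cubes. There is $C_1=C_1(U,U')$ with the following property. For all $L,\kappa>0$ there is $\delta>0$ such that, whenever $\theta$ is admissible with $\|\theta\|_{L^q(U)}\le L$ and $\nu_\theta(U)\le\delta$, some field $\Gamma$ satisfies*
$$\|\Gamma\|_{C^{\alpha_0}(U')}\le C_1L,\qquad\|\theta-\Gamma\|_{L^q(U')}\le\kappa .$$

## 4. The neck estimate

For $c,F\in\mathbb R^m$, define the radial modes
$$\Theta_c=c\otimes\frac x{|x|^2}=\nabla(c\log|x|),\qquad R_F=F\otimes\frac x{|x|^n}.$$
Then $Z(\Theta_c)=R_{|c|^{n-2}c}$. For $|c|=1$ and $\hat x=x/|x|$, the linearization $\mathcal A=DZ(\Theta_c)$ is
$$\mathcal A\xi=|x|^{2-n}\Big(\xi+(n-2)\big(\xi\cdot(c\otimes\hat x)\big)\,c\otimes\hat x\Big).$$
It is positive definite, and $\mathcal A\Theta_b=R_{b+(n-2)(b\cdot c)c}$.

**Lemma 3.** *Let $h\in C^1(\mathbb R^n\setminus\{0\},\mathbb R^m)$ satisfy $|\nabla h|\le C/|x|$. If $\Delta_nh=0$ or $\operatorname{div}(\mathcal A\nabla h)=0$ on $\mathbb R^n\setminus\{0\}$, then $\nabla h=\Theta_b$ for some $b\in\mathbb R^m$.*

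*Proof.* Let $Y$ denote the flux, $Z(\nabla h)$ or $\mathcal A\nabla h$. For $\lambda>0$, the map $h_\lambda=h(\lambda\,\cdot)$ solves the same equation, with flux $Y_\lambda$. The difference $w=h_\lambda-h$ is bounded. We have
$$(Y_\lambda-Y)\cdot\nabla w\gtrsim\rho|\nabla w|^2,\qquad|Y_\lambda-Y|\lesssim\rho|\nabla w|,$$
where $\rho=(|\nabla h|+|\nabla h_\lambda|)^{n-2}$ in the first case and $\rho=|x|^{2-n}$ in the second. In both cases $\rho\le C|x|^{2-n}$.

Let $\chi_L=\chi(L^{-1}\log|x|)$, where $\chi\in C_c^\infty(\mathbb R,[0,1])$ equals $1$ near $0$. Testing with $\chi_L^2w$ gives
$$\int\chi_L^2\rho|\nabla w|^2\le C\int|x|^{2-n}|\nabla\chi_L|^2=O(1/L).$$
So $w$ is constant. This constant is a continuous additive function of $\log\lambda$. Therefore $h=b\log|x|+h_0$, with $h_0$ homogeneous of degree $0$.

Now $Y\cdot\nabla h_0$ equals $|\nabla h|^{n-2}|\nabla h_0|^2$ or $|x|^{2-n}|\nabla h_0|^2$. It is nonnegative and homogeneous of degree $-n$. Testing with $\chi_Lh_0$ shows that $\int\chi_L\,Y\cdot\nabla h_0$ stays bounded as $L\to\infty$. Hence $\nabla h_0=0$. ∎

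The next lemma justifies linearization, although the defect is small only as a measure.

**Lemma 4.** *Let $|c|=1$, let $V\Subset\mathbb R^n\setminus\{0\}$ be open, and let $K\subset V$ be compact. Consider a sequence of admissible fields $\theta$ on $V$ and positive numbers $e\to0$ such that*
$$\|Z(\theta)-R_c\|_{L^s(V)}=O(e),\qquad\nu_\theta(V)=o(e).$$
*Then $\eta=\theta-\Theta_c$ satisfies*
$$\|\eta\|_{L^s(V)}=O(e),\qquad\|d\eta\|_{L^1(V)}=o(e),\qquad\|Z(\theta)-R_c-\mathcal A\eta\|_{L^s(K)}=o(e).$$

*Proof.* Constants may depend on $K$ and $V$. By (2.1), $|\eta|+|\eta|^{n-1}\lesssim|Z(\theta)-R_c|$. Thus
$$\int_V|\eta|^s+|\eta|^q=O(e^s).\tag{4.1}$$
Where $|\theta|\ge|\Theta_c|/2$, we have $|d\theta|\lesssim|\theta|^{n-2}|d\theta|$. The rest of $V$ has measure $O(e^s)$. By Hölder's inequality,
$$\|d\eta\|_{L^1(V)}\lesssim\nu(V)+\nu(V)^{2/n}O(e^{s(1-2/n)})=o(e).$$

The Taylor remainder satisfies $|Z(\theta)-R_c-\mathcal A\eta|\lesssim|\eta|^2+|\eta|^{n-1}$. Fix $0<\varepsilon<1$. Where $|\eta|\le\varepsilon$, the remainder is at most $C\varepsilon|\eta|$. Elsewhere it is at most $C_\varepsilon|\eta|^{n-1}$. So it suffices to prove that, for each $\varepsilon$,
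$$\int_{K\cap\{|\eta|>\varepsilon\}}|\eta|^q=o(e^s).\tag{4.2}$$

Fix $r_0\le1$ with $B_{10r_0}(x)\subset V$ for all $x\in K$. Let $0<\kappa\le\sigma<\varepsilon$, where $\sigma$ will depend only on $\varepsilon$ and $V$.

Let $x\in K$ be a Lebesgue point of $|\eta|^q$ with $|\eta(x)|>\varepsilon$. For small $e$, by (4.1), there is a largest $r_x\le10r_0$ with $\langle\eta\rangle_{q,B_{r_x}(x)}=\sigma$, and
$$r_x\le r_*:=C_\sigma e^{s/n}<r_0 .$$
Vitali's lemma gives disjoint balls $B_i=B_{r_i}(x_i)$ of this kind such that the $5B_i$ cover almost all of $K\cap\{|\eta|>\varepsilon\}$. They satisfy
$$\langle\eta\rangle_{q,10B_i}\le\sigma,\qquad\sum_i|B_i|=\sigma^{-q}O(e^s).$$
Call $B_i$ *heavy* if $\nu(10B_i)>\delta r_i^{n-1}$, where $\delta$ will depend only on $\kappa$ and $V$.

On a heavy ball, $M(1_V\nu)\gtrsim\delta/r_*$. By the weak $(1,1)$ inequality, the heavy balls have total measure at most $Cr_*\nu(V)/\delta=o(e^{1+s/n})$. This is $o(e^s)$, because $s<n/(n-1)$. So they contribute $o(e^s)$ to (4.2).

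Suppose $B_i$ is not heavy. On $B_{10}$, put $\tilde\theta=\theta(x_i+r_i\,\cdot)$ and $\tilde\Theta=\Theta_c(x_i+r_i\,\cdot)$. Then $\|\tilde\theta\|_{L^q}+\|\tilde\Theta\|_{C^1}\lesssim1$, and $\nu_{\tilde\theta}(B_{10})\lesssim\delta$ by (2.3). For small $\delta$, Lemma 2 gives $\Gamma$ with
$$\|\Gamma\|_{C^{\alpha_0}(B_5)}\lesssim1,\qquad\|\tilde\theta-\Gamma\|_{L^q(B_5)}\le\kappa .$$
The field $\Gamma-\tilde\Theta$ has $L^q(B_5)$ norm at most $C\sigma$. Its $C^{\alpha_0}$ norm is bounded independently of $\sigma$ and $\kappa$. We can therefore fix $\sigma$ so that $|\Gamma-\tilde\Theta|\le\varepsilon/2$ on $B_5$.

Wherever $|\tilde\theta-\tilde\Theta|>\varepsilon$, we then have $|\tilde\theta-\tilde\Theta|\le2|\tilde\theta-\Gamma|$. Hence
$$\int_{5B_i\cap\{|\eta|>\varepsilon\}}|\eta|^q\lesssim\kappa^q|B_i| .$$
Summing over $i$, the integral in (4.2) is at most $(\kappa/\sigma)^qO(e^s)+o(e^s)$. Since $\kappa$ is arbitrary, (4.2) follows. ∎

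Because $s<n/(n-1)$, the fields $R_F$ belong to $L^s_{\rm loc}(\mathbb R^n)$. Define the *radial excess*
$$E(z,r)=\min_{F\in\mathbb R^m}r^{n-1}\big\langle Z(\theta)-R_F(\cdot-z)\big\rangle_{s,B_r(z)} .$$

**Proposition 5 (neck estimate).** *If $\theta$ is admissible on $B_r(z)$ and $\|\theta\|_{L^n(B_r(z))}\le1$, then*
$$\sum_{k\ge0}E(z,2^{-k}r)\lesssim D(z,r).$$

*Proof.* Assume $z=0$ and $r=1$. Put
$$A_k=\{2^{-k-1}<|x|<2^{-k}\},\qquad\nu_k=\nu(A_k),\qquad\|Y\|_{(k)}=2^{-k(n-1)}\langle Y\rangle_{s,A_k}.$$
Let $e_k=\min_F\|Z(\theta)-R_F\|_{(k)}$, attained at $F_k$. Since $\|R_F\|_{(k)}\approx|F|$ and $\|\theta\|_n\le1$, we have $e_k+|F_k|\lesssim1$.

*Step 1: almost conservation of flux.* Let
$$\Pi_kY=2^{k+1}|S^{n-1}|^{-1}\int_{A_k}Y\hat x\,dx .$$
Then $\Pi_kR_F=F$ and $|\Pi_kY|\lesssim\|Y\|_{(k)}$. For $j>k$, test $\operatorname{div}Z(\theta)$ with the radial function that rises linearly from $0$ to $1$ across $A_j$ and falls linearly to $0$ across $A_k$. This gives $|\Pi_jZ(\theta)-\Pi_kZ(\theta)|\lesssim\sum_{l=k}^j\nu_l$. Therefore
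$$|F_j-F_k|\lesssim e_j+e_k+\sum_{l=k}^j\nu_l .\tag{4.3}$$

*Step 2: there is an integer $L=L(n,m)$ such that, for all $k\ge L$,*
$$e_k\le\tfrac12\max_{|j-k|\le L}e_j+L\sum_{|j-k|\le L}\nu_j .\tag{4.4}$$

Suppose not. For each $L$, take a counterexample and dilate it so that $k=0$. Write $e=e_0>0$ and $F=F_0$. Then $e_j<2e$ for $|j|\le L$. Together with (4.3), this gives
$$\|Z(\theta)-R_F\|_{(j)}\lesssim e\quad(|j|\le L),\qquad\sum_{|j|\le L}\nu_j<e/L .\tag{4.5}$$
As $L\to\infty$, the domains exhaust $\mathbb R^n\setminus\{0\}$, which is simply connected. Along a subsequence, one of two cases occurs.

*Case 1: $|F|/e$ is bounded.* By (2.3) and (4.5), Lemma 1 applies to $\theta/e^\gamma$. A subsequence converges in $L^q_{\rm loc}(\mathbb R^n\setminus\{0\})$ to a field $\nabla h$ with $\Delta_nh=0$. By (4.5) and (F1), $|\nabla h|\le C/|x|$. Lemma 3 shows that $Z(\theta)/e$ converges in $L^s(A_0)$ to some $R_G$. This contradicts the definition of $e$.

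*Case 2: $|F|/e\to\infty$.* Divide $\theta$ by $|F|^\gamma$ and apply an orthogonal map of $\mathbb R^m$. Then $F$ becomes a fixed unit vector $c$, and $e$ becomes $e/|F|$, which we again call $e$. Now $e\to0$, and the defect is $o(e)$ by (2.3).

By Lemma 4, the fields $\xi_L=(\theta-\Theta_c)/e$ are bounded in $L^s_{\rm loc}$, and
$$d\xi_L\to0,\qquad\operatorname{div}(\mathcal A\xi_L)\to0\qquad\text{in }W^{-1,s}_{\rm loc}(\mathbb R^n\setminus\{0\}).$$
Here we used that $L^1$ embeds locally in $W^{-1,s}$, because $s/(s-1)>n$. Let $\xi$ be a weak subsequential limit.

The operator $\zeta\mapsto(d\zeta,\operatorname{div}\mathcal A\zeta)$ has smooth coefficients and injective symbol. Indeed, for $y\ne0$, the condition $y\wedge\zeta=0$ forces $\zeta=b\otimes y$. Then $(\mathcal A\zeta)y=0$ gives $\mathcal A\zeta\cdot\zeta=0$, so $\zeta=0$. Hence, for $K\Subset V\Subset\mathbb R^n\setminus\{0\}$, we have the standard elliptic estimate
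$$\|\zeta\|_{L^s(K)}\le C\big(\|d\zeta\|_{W^{-1,s}(V)}+\|\operatorname{div}\mathcal A\zeta\|_{W^{-1,s}(V)}+\|\zeta\|_{W^{-1,s}(V)}\big).$$
Apply it to $\xi_L-\xi$. Since $L^s(V)$ embeds compactly in $W^{-1,s}(V)$, we get $\xi_L\to\xi$ strongly in $L^s_{\rm loc}$.

The limit is a smooth gradient with $\operatorname{div}\mathcal A\xi=0$. By (2.1) and (4.5), $2^{-j}\langle\xi\rangle_{s,A_j}\lesssim1$ for all $j\in\mathbb Z$. Interior estimates and dilation invariance give $|\xi|\le C/|x|$. By Lemma 3, $\mathcal A\xi=R_G$ for some $G$. Lemma 4 now yields $\|Z(\theta)-R_{c+eG}\|_{(0)}=o(e)$. This again contradicts the definition of $e$, and proves (4.4).

*Step 3: summation.* Put $y_k=L\sum_{|j-k|\le L}\nu_j$ for $k\ge L$, and $y_k=e_k$ for $0\le k<L$. For $k<L$ we have $e_k\lesssim a(0,1)^{n-1}$, so $\sum_ky_k\lesssim D(0,1)$. The sequence $(e_k)$ is bounded, so iterating (4.4) gives
$$e_k\le\sum_{i\ge0}2^{-i}\max_{j\ge0,\ |j-k|\le iL}y_j .$$
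Hence
$$\sum_ke_k\le\sum_i2^{-i}(2iL+1)\sum_jy_j\lesssim D(0,1).$$
Finally, let $\sigma=n/s-(n-1)>0$. Use $F_k$ as a competitor on $B_{2^{-k}}$ and apply (4.3):
$$E(0,2^{-k})\lesssim\sum_{j\ge k}2^{-\sigma(j-k)}\Big(e_j+e_k+\sum_{l=k}^j\nu_l\Big).$$
Summing over $k$ completes the proof. ∎

## 5. Proof of Theorem B

We first show that the radial excess controls the minors:
$$a(z,r)^{n-3}\,r^2\langle J(\theta)\rangle_{s,B_r(z)}\lesssim E(z,r).\tag{5.1}$$
Take $z=0$ and $r=1$, and let $Z(\Theta_c)$ attain the minimum defining $E$. Then $a^{n-1}\lesssim|c|^{n-1}+E$.

If $|c|^{n-1}\le E$, the left side of (5.1) is at most $a^{n-1}\lesssim E$, since $2s\le q$. Otherwise $a\lesssim|c|\le|\Theta_c|$ on $B_1$. Then (2.1) and (2.2) give $a^{n-3}J(\theta)\lesssim|Z(\theta)-Z(\Theta_c)|$ pointwise. This proves (5.1).

Write $D=D(0,4)$. We may assume $D>0$. Extend $\theta$ and $\nu$ by zero outside $B_4$. We shall choose constants $\lambda\ge4$, $\delta>0$ and $C_0$, in this order, depending only on $n$ and $m$.

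*Step 1: stopping cubes.* Put $t_j=\lambda^jC_0D^\gamma$ for $j\ge0$. Consider the maximal dyadic cubes $S$ with $\langle\theta\rangle_{q,3S}>t_j$, and let $\mathcal S_j$ consist of those that meet $B_1$. Any cube satisfying this inequality has $|S|\lesssim C_0^{-q}$. So maximal cubes exist, and $5S\subset B_2$ for $S\in\mathcal S_j$ if $C_0$ is large.

Let $S\in\mathcal S_j$. Comparison with the ancestors of $S$ gives
$$t_j<\langle\theta\rangle_{q,3S}\le2^{n/q}t_j,\qquad\langle\theta\rangle_{q,V}\le C(n)\,t_j\ \text{ for every ball or cube }V\supset S.\tag{5.2}$$
In particular, no cube belongs to two of the families $\mathcal S_j$. Each cube of $\mathcal S_{j+1}$ lies in a unique cube of $\mathcal S_j$, and we call it a *child* of that cube.

Let $\ell(S)$ be the side length of $S$, and put
$$a_S=t_j\,\ell(S),\qquad w_S=\ell(S)^2\langle J(\theta)\rangle_{s,S}.$$
Then $a_S\le C(n)\|\theta\|_n\le C(n)$, and $w_S\lesssim a_S^2$. Call $S$ *active* if $\nu(5S)\ge\delta a_S^{n-1}$.

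Suppose $S\in\mathcal S_j$ is not active, and let $x_S$ be its centre. Given $\kappa>0$, if $\delta$ is small enough, (2.3) and (5.2) allow us to apply Lemma 2 to $\theta(x_S+\ell(S)\,\cdot)/t_j$. We obtain $\Gamma$ on $3S$ with
$$|\Gamma|\le C_2t_j,\qquad\langle\theta-\Gamma\rangle_{q,3S}\le\kappa t_j,$$
where $C_2=C_2(n,m)$ is independent of $\kappa$.

Fix $\lambda=\max(4,C_2+1)$. Every child $S'$ of $S$ has $3S'\subset3S$ and $\langle\theta-\Gamma\rangle_{q,3S'}>t_j$. By the weak $(1,1)$ inequality, the children have total measure at most $C\kappa^q|S|$. We fix $\kappa$, and with it $\delta$, so that every inactive $S$ satisfies
$$\sum_{S'\text{ child of }S}|S'|\le\vartheta|S|,\qquad\text{where }\ \lambda^{n-2}\vartheta^{1-1/s}=\tfrac12 .\tag{5.3}$$

*Step 2: reduction to active cubes.* We have $W(x)\lesssim\sup_{S\ni x}\langle\theta\rangle_{q,3S}$, with the supremum over dyadic cubes. Therefore
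$$\int_{B_1}W^{n-2}J(\theta)\lesssim t_0^{n-2}\int_{B_1}|\theta|^2+\sum_j\sum_{S\in\mathcal S_j}t_j^{n-2}\int_SJ(\theta).$$
The first term is $\lesssim D^{n\gamma}=D^{1+\gamma}$.

Call a stopping cube a *root* if it is active or belongs to $\mathcal S_0$. Assign each stopping cube to the smallest root containing it. For a root $T\in\mathcal S_j$, let $V_i$ be the union of the cubes of $\mathcal S_{j+i}$ assigned to $T$. By (5.3), $|V_i|\le\vartheta^{i-1}|T|$. Hölder's inequality gives
$$\sum_{i\ge0}t_{j+i}^{n-2}\int_{V_i}J(\theta)\lesssim t_j^{n-2}|T|\,\langle J(\theta)\rangle_{s,T}=a_T^{n-2}w_T .$$
The roots in $\mathcal S_0$ contribute at most $Ct_0^n\sum_{T\in\mathcal S_0}|T|\lesssim D^{1+\gamma}$. It remains to prove
$$\sum_{T\text{ active}}a_T^{n-2}w_T\lesssim D^{1+\gamma}.\tag{5.4}$$

*Step 3: a doubling ball for each active cube.* Fix a power of two $c_n\ge3\sqrt n$, and put $\Lambda_0=4^{(3n+1)(n-1)}$. For active $T$, let $\rho_i=4^ic_n\ell(T)$, so that $5T\subset B_{\rho_0}(x_T)$. Let $i=i(T)\ge0$ be the first index with
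$$\nu(B_{4\rho_i}(x_T))\le\Lambda_0\,\nu(B_{\rho_i}(x_T)).$$
It exists because $\nu$ is finite. Put
$$B_T=B_{\rho_i}(x_T),\qquad r_T=2\rho_i,\qquad\mu_T=\nu(B_T).$$
By minimality of $i$, we have $\mu_T\ge\Lambda_0^i\,\delta a_T^{n-1}$. Equivalently,
$$a_T\le\delta^{-\gamma}4^{-(3n+1)i}\mu_T^\gamma .\tag{5.5}$$
Since $a_T\ge C_0D^\gamma\ell(T)$ and $\mu_T\le D$, it follows that $r_T\le2c_n\delta^{-\gamma}/C_0$. We fix $C_0$ so large that this is at most $1$. Then $r_T=2^{-k}$ for some $k\ge0$, and $B_T\subset B_3$.

Let $z\in B_T$. Then $3T\subset B_{r_T}(z)\subset4B_T$. By these inclusions and (5.2),
$$4^{-i}a_T\lesssim a(z,r_T)\lesssim4^ia_T,\qquad w_T\lesssim4^{ni}\,r_T^2\langle J(\theta)\rangle_{s,B_{r_T}(z)} .$$
Using (5.1), (5.5) and the doubling property of $B_T$, we deduce
$$a_T^{n-3}w_T\lesssim4^{2ni}E(z,r_T),\qquad D(z,r_T)\lesssim\mu_T .$$
Multiply the first inequality by (5.5), and average over $z\in B_T$ with respect to $\nu$. Since $\gamma-1<0$, the second inequality then gives
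$$a_T^{n-2}w_T\lesssim4^{-(n+1)i}\int_{B_T}E(z,r_T)\,D(z,r_T)^{\gamma-1}\,d\nu(z).\tag{5.6}$$

*Step 4: summation along necks.* Fix $z$, $k$ and $i$. There are at most $C4^{ni}$ active cubes with $z\in B_T$, $r_T=2^{-k}$ and $i(T)=i$. Indeed, they have a common side length comparable to $4^{-i}2^{-k}$, and they lie in $B_{2^{-k}}(z)$. Summing (5.6) therefore gives
$$\sum_{T\text{ active}}a_T^{n-2}w_T\lesssim\int_{B_3}\sum_{k\ge0}E(z,2^{-k})\,D(z,2^{-k})^{\gamma-1}\,d\nu(z),$$
where terms with $E=0$ are omitted.

For $z\in B_3$, put $G_k=\sum_{j\ge k}E(z,2^{-j})$. Proposition 5 gives $G_k\lesssim D(z,2^{-k})$. So the integrand is at most a constant times
$$\sum_k(G_k-G_{k+1})\,G_k^{\gamma-1}\le\int_0^{G_0}t^{\gamma-1}dt\lesssim D(z,1)^\gamma\lesssim D^\gamma .$$
Since $\nu(B_3)\le D$, this proves (5.4) and Theorem B. ∎

## 6. Proof of Theorem A

Constants may now also depend on $N$ and $\Lambda$. For a ball $B\subset U$ of radius $r$, put
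$$a(B)=r\langle\nabla u\rangle_{q,B},\qquad W_B=\big(M(1_B|\nabla u|^q)\big)^{1/q},\qquad\Psi(B)=\int_BW_B^{n-2}J(\nabla u).$$
The quantities $a$ and $\Psi$, and the hypothesis (1.3), are invariant under translations and dilations.

Suppose $B_8\subset U$ and $\|\nabla u\|_{L^n(B_8)}\le\varepsilon_0\le1$. Write $a,W,\Psi$ for the quantities associated with $B_8$. By the maximal theorem,
$$a+\|W\|_{L^n(\mathbb R^n)}\lesssim\|\nabla u\|_{L^n(B_8)},\qquad\Psi\lesssim\|\nabla u\|^n_{L^n(B_8)}.\tag{6.1}$$

*Step 1: the potential and its curvature.* Write $P=P(u)\in W^{1,n}\cap L^\infty$, and put $\Omega=(2P-I)\,dP$. Since $(2P-I)^2=I$, the matrices $2P-I$ and $dP$ anticommute. Hence $\Omega$ is antisymmetric and $\Omega\wedge\Omega=-dP\wedge dP$. Also $d\Omega=2\,dP\wedge dP\in L^{n/2}$.

Extend $y\mapsto P(y)$ to a $C^1$ map on $\mathbb R^m$. The chain rule gives
$$F_\Omega=dP\wedge dP=\sum_{i,j}(\partial_iP\,\partial_jP)(u)\,du^i\wedge du^j,\qquad\text{so}\qquad|F_\Omega|\lesssim J(\nabla u).\tag{6.2}$$

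Differentiating $P\,du=du$ gives $dP\wedge du=0$. Taking the divergence of $PZ(\nabla u)=Z(\nabla u)$ gives $\Delta_nu=\nabla P\cdot Z(\nabla u)+P\Delta_nu$. By anticommutation, $\Omega\cdot Z(\nabla u)=-\nabla P\cdot Z(\nabla u)$. Therefore
$$\Omega\wedge du=0,\qquad\Delta_nu+\Omega\cdot Z(\nabla u)=P\Delta_nu .\tag{6.3}$$

*Step 2: the gauge.* On $B_8$ we have $J(\nabla u)^{n/2}\le W^{n-2}J(\nabla u)$. Thus $\|F_\Omega\|_{n/2}\lesssim\Psi^{2/n}$, which is small if $\varepsilon_0$ is small.

Mollifications $\Omega_k$ of $\Omega$ converge to $\Omega$ in $L^n(B_6)$, and $F_{\Omega_k}\to F_\Omega$ in $L^{n/2}(B_6)$. Apply (F3) to obtain $Q_k$ and $\omega_k$. The forms $\omega_k$ are bounded in $W^{1,n/2}$, so a subsequence converges weakly there and strongly in $L^2$. Also $dQ_k=Q_k\Omega_k-\omega_kQ_k$ is bounded in $L^n$.

In the limit we obtain $Q\in W^{1,n}(B_6,SO(m))$ and $\omega=Q\Omega Q^T-dQ\,Q^T\in W^{1,n/2}$ with
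$$\operatorname{div}\omega=0,\qquad d\omega+\omega\wedge\omega=QF_\Omega Q^T,\qquad\int_{B_6}|\omega|^n\lesssim\Psi^2 .\tag{6.4}$$

Set $\theta=Q\,du$. Then $|\theta|=|\nabla u|$, $J(\theta)=J(\nabla u)$ and $Z(\theta)=QZ(\nabla u)$. By (6.3),
$$d\theta=-\omega\wedge\theta,\qquad\operatorname{div}Z(\theta)=-\omega\cdot Z(\theta)+QP\Delta_nu .$$
So $\theta$ is admissible on $B_6$. For $1\le p\le n$ we have
$$W^{n-p}|\omega|^p\le W^{n-1}|\omega|+|\omega|^n .\tag{6.5}$$
Using (1.3), (6.4), and (6.5) with $p=n/2$, we obtain
$$\nu_\theta(B_4)\lesssim\Psi+\int_{B_4}W^{n-1}|\omega| .\tag{6.6}$$

*Step 3: the defect is controlled by $\Psi$.* Since $n-1<q$, (F4) and (6.1) give
$$I_1(W^{n-1})\lesssim\varepsilon_0W^{n-2},\qquad\int_{B_8}W^{n-1}\lesssim a^{n-1}.$$
Take $\chi\in C_c^\infty(B_6,[0,1])$ with $\chi=1$ on $B_4$. Put $X=\int\chi W^{n-1}|\omega|$, which is finite.

Every compactly supported Sobolev 1-form $\zeta$ satisfies $|\zeta|\lesssim I_1(|d\zeta|+|\operatorname{div}\zeta|)$. Apply this to $\chi\omega$. By (6.2), (6.4) and Fubini's theorem,
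$$X\lesssim\varepsilon_0\int W^{n-2}\big(\chi J(\nabla u)+\chi|\omega|^2+|\nabla\chi||\omega|\big).$$
The first term of the integral is at most $\Psi$. By (6.4) and (6.5), the second is at most $X+C\Psi^2$. The third is at most
$$C\int_{B_6}\big(W^{n-1}+|\omega|^{n-1}\big)\lesssim a^{n-1}+\Psi^{2(n-1)/n}\lesssim a^{n-1}+\Psi .$$
For small $\varepsilon_0$ we absorb $X$ into the left side. Then (6.6) becomes
$$\nu_\theta(B_4)\lesssim\Psi+\varepsilon_0a^{n-1}.\tag{6.7}$$

*Step 4: decay.* By Theorem B, (6.7) and (6.1), every $\tau\le1$ satisfies
$$\Psi(B_\tau)\le C(\Psi+a^{n-1})^{1+\gamma}\le C\varepsilon_0(\Psi+a^{n-1}).\tag{6.8}$$

Next we estimate $a(B_\tau)$. We may assume $a>0$. Given $\kappa$, if $\nu_\theta(B_4)\le\delta a^{n-1}$ with $\delta$ small, then (2.3) and Lemma 2, applied to $\theta/a$, give
$$a(B_\tau)\le C(\tau+\tau^{1-n/q}\kappa)\,a .$$
Fix $\tau$, then $\kappa$ and $\delta$, so that this implies $a(B_\tau)^{n-1}\le a^{n-1}/4$. If instead $\nu_\theta(B_4)>\delta a^{n-1}$, then $a(B_\tau)^{n-1}\le C_\tau a^{n-1}\le C_\tau\delta^{-1}\nu_\theta(B_4)$. In both cases, (6.7) gives
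$$a(B_\tau)^{n-1}\le\big(\tfrac14+C_3\varepsilon_0\big)a^{n-1}+C_3\Psi,\tag{6.9}$$
where $\tau$ and $C_3\ge1$ are independent of $\varepsilon_0$.

Put $\mathcal E(B)=a(B)^{n-1}+4C_3\Psi(B)$. For small $\varepsilon_0$, (6.8) and (6.9) yield
$$\mathcal E(B_\tau)\le\tfrac12\,\mathcal E(B_8).$$
Now let $B_R(x)$ be as in the theorem. Rescale this inequality and iterate it, starting from $B_{R/2}(y)$ with $y\in B_{R/2}(x)$. Using (6.1), we find $\alpha\in(0,1)$ such that
$$a(B_r(y))\lesssim(r/R)^\alpha\|\nabla u\|_{L^n(B_R(x))}\qquad(0<r\le R/2).$$
Morrey's Dirichlet growth theorem gives the stated Hölder estimate. Every point of $U$ is the centre of a ball of small energy, so $u\in C^\alpha_{\rm loc}(U)$.

*Step 5: Hölder continuity of the gradient.* This step is standard. We work in a compact subset of $U$, with constants depending on $u$. By (1.3) and (6.3), $|\Delta_nu|\lesssim|\nabla u|^n$.

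On a small ball $B_r$, let $h$ minimize $\int|\nabla h|^n$ in $u+W^{1,n}_0(B_r,\mathbb R^m)$. Projection onto a closed convex set does not increase the energy, and the minimizer is unique. So $h$ takes values in the closed convex hull of $u(B_r)$, and $|u-h|\lesssim r^\alpha$. Testing both equations with $u-h$ and using (2.1) gives
$$\int_{B_r}|\nabla u-\nabla h|^n\lesssim r^\alpha\int_{B_r}|\nabla u|^n .$$
By (F1), for $\rho\le r/2$,
$$\int_{B_\rho}|\nabla u|^n\lesssim\big((\rho/r)^n+r^\alpha\big)\int_{B_r}|\nabla u|^n .$$
Iteration gives $\int_{B_r}|\nabla u|^n\le C_\sigma r^{n-\sigma}$ for every $\sigma>0$. Using (F1) once more, with $(\nabla u)_\rho$ the mean of $\nabla u$ on $B_\rho$,
$$\big\langle\nabla u-(\nabla u)_\rho\big\rangle_{n,B_\rho}^n\le C_\sigma\big((\rho/r)^{n\alpha_0}+(r/\rho)^nr^\alpha\big)\,r^{-\sigma}.$$
Choose $\rho=r^{1+\alpha/(2n)}$ and $\sigma=\alpha\alpha_0/4$. The right side is then bounded by a constant times a positive power of $\rho$. By Campanato's criterion, $\nabla u$ is locally Hölder continuous. ∎
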